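\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question*}{Question}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\dra}{\dashrightarrow}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}

\title{Frobenius and the birational geometry of higher index Fano hypersurfaces}
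\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

The birational maps of a Fano hypersurface become much harder to control as its index grows. In this paper we give a way to control them using the Frobenius morphism, which works when the index is as large as a fixed fraction of the dimension. In this range we show that a very general hypersurface has no nontrivial birational automorphisms, and we describe its rationally connected fibrations with the largest possible base.

Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $d\le n+1$. Its \textit{index} is $r=n+2-d$. Starting with the work of Iskovskikh and Manin \cite{IM} on quartic threefolds, the Noether--Fano method has led to a proof that complex hypersurfaces of index one and dimension at least three are birationally superrigid (see \cite{dF} and the survey \cite{KollarSurvey}). Pukhlikov \cite{Puk} proved that $\Bir(X)$ is trivial for a general $X$ of index two and dimension at least 14. We know of no published result that determines $\Bir(X)$ when $r\ge3$ and $d\ge 4$.

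Using the differential forms of Koll\'ar \cite{Kollar95}, Chen and Stapleton \cite{CS} found singular Fano varieties of arbitrarily large index in characteristic $p$ with trivial birational automorphism groups. They asked whether finiteness in characteristic $p$ could be used to prove finiteness over the complex numbers. Chen, Ji and Stapleton \cite{CJS} showed by specialization that $\Bir(X)$ is torsion free for a very general complex hypersurface with $d\ge5\lceil(n+3)/6\rceil$. That method does not reach elements of infinite order, which may specialize to the identity. We answer the question of \cite{CS} by proving triviality in \textit{every} large characteristic:

\begin{thmA}
Let $X\subset\PP^{n+1}_k$ be a very general hypersurface of degree $d$, where
\[
\tfrac89(n+5)\le d\le n+1.
\]
If the characteristic of $k$ is zero or at least $d^2$, then $\Bir(X)$ is trivial.
\end{thmA}

\noindent In terms of the index, the lower bound on $d$ reads $n\ge 9r+22$.

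Linear projection fibers $X$ over $\PP^{r-1}$ with Fano fibers, and over $\PP^r$ with Calabi--Yau fibers. Pukhlikov \cite[Conj.~1]{Puk} conjectured that if $d\ge\lfloor(n+5)/2\rfloor$, then the base of a rationally connected fibration of $X$ has dimension at most $r-1$, with equality only for linear projections. The equality case needs a small correction. When $r=3$ the map $(x_0/x_1,x_2/x_3)\colon X\dra\PP^1\times\PP^1$ has Fano fibers. These are linear sections, but their spans have no common subspace of codimension three, so the map is not a projection. We prove the corrected conjecture for the hypersurfaces of Theorem A, together with a version for all fibers that are not of general type.

\begin{thmB}
Let $X$ be a very general complex Fano hypersurface of index $r$ and dimension $n\ge9r+22$. Let $\pi\colon X\dra B$ be a rational fibration, and assume that a desingularization $T$ of its general fiber is not of general type.
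\begin{enumerate}
\item We have $\dim B\le r$. If $H^0(T,K_T)=0$ (e.g.\ if $T$ is uniruled), then $\dim B\le r-1$.
\item If equality holds in either bound, then $\pi$ extends to a rational fibration $\PP^{n+1}\dra B$ whose general fiber is a linear space.
\end{enumerate}
\end{thmB}

The inequality behind Theorem B also restricts the Fano models of $X$. For $r=2$ and factorial terminal $X'$, the next statement is \cite[Cor.~1(ii)]{Puk}.

\begin{corC}
Let $X$ be as in Theorem B. Let $X'$ be a normal $\QQ$-factorial projective variety of Picard number one with $-K_{X'}\equiv r'L'$, where $L'$ is an ample and globally generated line bundle and $r'\ge r$. Then every birational map $X\dra X'$ is an isomorphism.
\end{corC}

The proofs use neither the minimal model program nor Koll\'ar's forms. Let $q$ be a power of $p$. We write a form $G$ on $X$ as $\sum g_\alpha^qe_\alpha$ with the degrees of the $e_\alpha$ as small as possible, and call the largest of these degrees the \textit{level} of $G$. On a general hypersurface, forms of low degree span a subbundle of the Frobenius pushforward of a line bundle; we call this property \textit{exactness}. It implies that the levels of monomials in the forms defining a birational map avoid a gap of length proportional to $q$. On the other hand, multiplying by one of these forms raises the level by an amount independent of $q$. For $q\gg0$ the gap cannot be crossed, and this replaces the analysis of maximal singularities.

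We do not reach the full range of Pukhlikov's conjecture, and we say nothing about special smooth hypersurfaces. The constant $8/9$ comes only from our proof of exactness. In the terminology of Definition~\ref{def:exact}, a positive answer to the following question would improve it to $3/4+\epsilon$ in large dimensions.

\begin{question*}
Fix $\epsilon>0$ and let $n\gg0$. In large characteristic, is a general Fano hypersurface of degree at least $n/2$ always $(q,M)$-exact for $M\le(\frac12-\epsilon)nq$?
\end{question*}

\noindent\textbf{Outline and conventions:} In \S1 we introduce exactness and levels, and derive an inequality of Noether--Fano type. In \S2 we show that general hypersurfaces are exact. In \S3 we pass to characteristic zero and prove Theorems A and B and Corollary C.

The field $k$ is algebraically closed. A hypersurface is \textit{very general} if the coefficients of its equation are algebraically independent over the prime field. A \textit{rational fibration} is a dominant rational map $X\dra B$ with irreducible general fiber and $0<\dim B<\dim X$. A divisor class is \textit{$\QQ$-effective} if it is $\QQ$-linearly equivalent to an effective $\QQ$-divisor.

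\section{Levels and a Noether--Fano inequality}

This section proves Theorem~\ref{thm:dichotomy}, from which the main results will follow. We assume that $k$ has characteristic $p>0$, and $q$ always denotes a power of $p$. For an ideal $\mathfrak a$, the ideal generated by the $q$th powers of its elements is written $\mathfrak a^{[q]}$.

Let $X=(F=0)\subset\PP^{n+1}$ be a smooth hypersurface of degree $d$, dimension $n\ge3$ and index $r\ge1$. Set $S=k[x_0,\dots,x_{n+1}]$ and $R=S/(F)$. A \textit{form} is a homogeneous element of $R$. By the Grothendieck--Lefschetz theorem, $\operatorname{Pic}(X)$ is generated by $\Oc_X(1)$ and $R$ is factorial.

When working at a closed point $o\in X$, we choose coordinates with $o=[1:0:\cdots:0]$ and regard forms as elements of the local ring $(\Oc_o,\mf_o)$ of $X$ by setting $x_0=1$. We write
\[
I=(x_1,\dots,x_{n+1})\subset S\qquad\text{and}\qquad\bar R=R/I^{[q]}R.
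\]

\begin{definition}\label{def:exact}
The hypersurface $X$ is \textit{$(q,M)$-exact} if for every closed point $o\in X$ and every $j\le M$:
\begin{enumerate}
\item[(a)] multiplication by $F$ is injective from $(S/I^{[q]})_{j-d}$ to $(S/I^{[q]})_j$, and
\item[(b)] the map $\bar R_j\to\Oc_o/\mf_o^{[q]}$ is injective.
\end{enumerate}
\end{definition}

\noindent Condition (b) says that a form of degree at most $M$ vanishes on the Frobenius neighborhood of a point only for the obvious reason.

Fix forms $e_\alpha$ that lift a homogeneous basis of $R/(x_0^q,\dots,x_{n+1}^q)$. By Nakayama's lemma they generate $R$ as a module over its subring $R^q$ of $q$th powers.

\begin{definition}
The \textit{level} $\lev(G)$ of a nonzero form $G$ is the least integer $j$ for which there is an identity
\[
h^qG=\sum_{\deg e_\alpha\le j}g_\alpha^qe_\alpha
\]
with $g_\alpha\in R$ and $h$ a nonzero form.
\end{definition}

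Taking homogeneous parts, we may assume that the $g_\alpha$ are forms and that only those $e_\alpha$ with $\deg e_\alpha\equiv\deg G\pmod q$ appear. In particular $\lev(G)\equiv\deg G\pmod q$. If $f$ is a nonzero form, then $fe_\alpha$ is an $R^q$-linear combination of the $e_\beta$ of degree at most $\deg f+\deg e_\alpha$. Therefore
\begin{equation}\label{eq:step}
\lev(fG)\le\lev(G)+\deg f.
\end{equation}

\begin{lemma}\label{lem:basis}
Assume that $X$ is $(q,M)$-exact, and let $j\le M$.
\begin{enumerate}
\item For every $o\in X$, the $e_\alpha$ with $\deg e_\alpha\le j$ and $\deg e_\alpha\equiv j\pmod q$ are part of a basis of $\Oc_o$ over $\Oc_o^q$.
\item A form $G$ of level $j$ can be written as $G=\sum g_\alpha^qe_\alpha$, where the sum runs over these $\alpha$, the $g_\alpha$ are forms, and $g_\alpha\ne0$ for some $\alpha$ with $\deg e_\alpha=j$.
\end{enumerate}
\end{lemma}

\begin{proof}
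As $X$ is smooth, $\Oc_o$ is free over $\Oc_o^q$. So for (1) it is enough to show that these $e_\alpha$ are linearly independent in $\Oc_o/\mf_o^{[q]}$. We use induction on $j$, the case $j<0$ being empty. Suppose that $\sum c_\alpha^qe_\alpha\in\mf_o^{[q]}$ with $c_\alpha\in k$, and set $n_\alpha=(j-\deg e_\alpha)/q$. By condition (b), the form $\sum(c_\alpha x_0^{n_\alpha})^qe_\alpha$ lies in $I^{[q]}R$. Expanding its coefficients with respect to $x_1^q,\dots,x_{n+1}^q$ in terms of the $e_\alpha$ gives forms $h_\alpha\in IR$ of degree $n_\alpha$ with
\[
\sum(c_\alpha x_0^{n_\alpha}-h_\alpha)^qe_\alpha=0.
\]
Reducing modulo $(x_0^q,\dots,x_{n+1}^q)$ shows that $c_\alpha=0$ when $n_\alpha=0$, and for these $\alpha$ we also have $h_\alpha=0$. The remaining $e_\alpha$ have degree at most $j-q$, so they are independent over $\Oc_o^q$ by induction. Hence $c_\alpha x_0^{n_\alpha}=h_\alpha$ for all $\alpha$. Evaluating at $o$ gives $c_\alpha=0$.

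For (2), write $G=\sum(g_\alpha/h)^qe_\alpha$. By (1), each $g_\alpha/h$ is regular at every point of $X$, so it is a form. The last assertion follows from the minimality of $j$.
\end{proof}

For the rest of the section we fix the following data:
\begin{enumerate}
\item[(i)] a birational morphism $\mu\colon Y\to X$, where $Y$ is smooth but not necessarily proper, and the class $H=\mu^*\Oc_X(1)$;
\item[(ii)] a line bundle $L$ on $Y$ with sections $s_0,\dots,s_b$, where $b\ge1$;
\item[(iii)] a closed point $o\in X$ at which the rational map $\phi=[s_0:\cdots:s_b]\colon X\dra\PP^b$ is defined and smooth.
\end{enumerate}
Let $T\subset X$ be the closure of the irreducible component through $o$ of the fiber of $\phi$. After a linear change of the $s_i$ we assume that $\phi(o)=[1:0:\cdots:0]$. Write $\phi=[f_0:\cdots:f_b]$ with forms $f_i$ of degree $m$ that have no common factor. Then $f_0(o)\ne0$, and the functions $t_i=f_i/f_0$ for $1\le i\le b$ are part of a regular system of parameters of $\Oc_o$.

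We first bound levels from above. The estimate \eqref{eq:ord} below is the standard one comparing test ideals with multiplier ideals \cite{HY}; the coefficients $g_\alpha$ lie in a test ideal by the description in \cite{BMS}.

\begin{proposition}\label{prop:upper}
Assume that $X$ is $(q,M)$-exact. Let $G$ be a monomial of degree $\ell$ in $f_0,\dots,f_b$ whose level $j$ is at most $M$.
\begin{enumerate}
\item The class $2K_Y+\frac\ell qL+\big(2r-\frac jq\big)H$ is $\QQ$-effective.
\item If $q$ divides $\ell$, then the line bundle $K_Y+\frac\ell qL+\big(r-\frac jq\big)H$ is effective.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Delta\sim K_Y+rH$ be the Jacobian divisor of $\mu$. It is effective and contains every divisor contracted by $\mu$. Let $\Phi$ be the largest divisor contained in all of the $\operatorname{div}(\mu^*f_i)$. Its components are contracted by $\mu$, because the $f_i$ have no common factor. The moving part of the linear system spanned by the $s_i$ has class $mH-\Phi$, so $L-(mH-\Phi)$ is effective.

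Write $G$ as in Lemma~\ref{lem:basis}(2), and choose $g=g_\alpha\ne0$ with $\deg e_\alpha=j$. Then $\deg g=(\ell m-j)/q$. We claim that for every prime divisor $E\subset Y$,
\begin{equation}\label{eq:ord}
\ord_E(\mu^*g)+\ord_E\Delta\ge\left\lfloor\tfrac\ell q\ord_E\Phi\right\rfloor.
\end{equation}

Let $\mathcal C$ be the iterate of the Cartier operator on rational $n$-forms that satisfies $\mathcal C(h^q\eta)=h\,\mathcal C(\eta)$. We use two standard facts \cite[\S1.3]{BK}. First, $\mathcal C$ preserves regular $n$-forms on any smooth model, so that $\ord_E\mathcal C(\eta)\ge\lfloor\ord_E(\eta)/q\rfloor$. Second, let $\omega$ generate $\omega_X$ at a closed point $z$. Then every additive map $\psi\colon\Oc_z\to\Oc_z$ with $\psi(h^qa)=h\psi(a)$ is given by $\psi(a)\omega=\mathcal C(ca\omega)$ for some $c\in\Oc_z$.

Take $z\in\mu(E)$. By Lemma~\ref{lem:basis}(1) we have $g=\psi(G)$ for such a map $\psi$. Thus $g\omega=\mathcal C(cG\omega)$. Since $\ord_E\omega=\ord_E\Delta$ and $\ord_E(cG\omega)\ge\ell\ord_E\Phi$, this proves \eqref{eq:ord}.

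By \eqref{eq:ord}, the divisor $\operatorname{div}(\mu^*g)+\Delta-\lfloor\frac\ell q\Phi\rfloor$ is effective. Its class is
\[
K_Y+\tfrac\ell q(mH-\Phi)+\big(r-\tfrac jq\big)H+\big\{\tfrac\ell q\Phi\big\},
\]
where braces denote the fractional part. If $q$ divides $\ell$, then $q$ divides $j$ and the last term vanishes, which gives (2). In general the last term is at most $\Delta$, which gives (1).
\end{proof}

Next we bound the level of one particular monomial from below.

\begin{proposition}\label{prop:lower}
The following holds for all sufficiently large $q$. Assume that $X$ is $(q,M)$-exact, and that
\[
G=f_0^b(f_1\cdots f_b)^{q-1}
\]
has level $j\le M-q$. Then $j\ge bq$. If $j=bq$, then $T$ lies in a linear subspace of codimension $b$ in $\PP^{n+1}$.
\end{proposition}

\begin{proof}
We begin with some choices that do not depend on $q$. Let $J\subset R$ be the homogeneous prime ideal of $T$. It has height $b$, and it localizes to $(t_1,\dots,t_b)$ at $o$. For $D$ large, general elements $h_1,\dots,h_b\in J_D$ form a regular sequence in $R$ and generate $J$ locally at $o$. Write $(h)$ for the ideal they generate, and choose a form $\theta$ with $\theta(o)\ne0$ and $\theta J\subset(h)$. Finally, choose the coordinates so that $x_1,\dots,x_c$ are a basis for the linear forms vanishing on $T$. We assume that
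\[
q>bD\deg T+\deg\theta.
\]

Write $G=\sum g_\alpha^qe_\alpha$ as in Lemma~\ref{lem:basis}(2), and set
\[
G'=\sum g_\alpha(o)^q\,x_0^{\,j-\deg e_\alpha}e_\alpha\in R_j.
\]
The forms $G$ and $G'$ have the same image in $\Oc_o/\mf_o^{[q]}$. This image is a unit times $(t_1\cdots t_b)^{q-1}$, so it is nonzero and is killed by $t_1,\dots,t_b$. By condition (b), in $\bar R$ we have $h_iG'=0$ for all $i$, while $\theta G'\ne0$. So $G'$ defines a class of degree $j+bD$ in the top Koszul homology $H_b(h_1,\dots,h_b;\bar R)$, and this class is not killed by $\theta$.

The Koszul homology of $x_1^q,\dots,x_{n+1}^q$ on $R$ is $\operatorname{Tor}^S_\bullet(S/I^{[q]},R)$. By condition (a), its higher groups vanish in degrees at most $M$. The tensor product of the two Koszul complexes therefore gives isomorphisms
\[
H_b(h_1,\dots,h_b;\bar R)_l\cong H_b\big(x_1^q,\dots,x_{n+1}^q;R/(h)\big)_l\qquad(l\le M),
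\]
compatible with multiplication by forms. Represent the image of our class by a cycle $z=(z_\kappa)$. Here $\kappa$ runs over the $b$-element subsets of $\{1,\dots,n+1\}$, and $z_\kappa\in R/(h)$ has degree $j-bq+bD$. As $j+bD+\deg\theta\le M$, we have $\theta z\ne0$. Hence some $z_\kappa$ is nonzero modulo $J$. In particular $j-bq+bD\ge0$. Since $j$ is a multiple of $q$ and $q>bD$, we get $j\ge bq$.

Suppose now that $j=bq$, so that the $z_\kappa$ have degree $bD$. We claim that a relation
\begin{equation}\label{eq:relation}
\sum_{i>c}a_ix_i^q=0\qquad\text{with }a_i\in(R/J)_{bD}
\end{equation}
forces all the $a_i$ to vanish. Let $y$ be a smooth point of $T$ with $x_0(y)\ne0$, and work in the chart $x_0=1$. Then
\[
\sum_{i>c}x_i(y)^qa_i=-\sum_{i>c}a_i\big(x_i-x_i(y)\big)^q
\]
vanishes to order at least $q$ at $y$. A nonzero form of degree $bD$ on $T$ vanishes at $y$ to order at most $bD\deg T<q$. So $\sum x_i(y)^qa_i=0$. The $x_i$ with $i>c$ are linearly independent on $T$, so the vectors $(x_i(y)^q)_{i>c}$ span $k^{n+1-c}$ as $y$ varies. This proves the claim.

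Modulo $J$, the cycle condition on $z$ gives one relation \eqref{eq:relation} for each set $\kappa'$ with $b-1$ elements, in which $a_i=\pm z_{\kappa'\cup\{i\}}$ for $i\notin\kappa'$ and $a_i=0$ otherwise. So $z_\kappa$ vanishes modulo $J$ unless $\kappa\subset\{1,\dots,c\}$. Some $z_\kappa$ does not vanish, and therefore $c\ge b$.
\end{proof}

\begin{theorem}\label{thm:dichotomy}
Assume that $X$ is $(q,(2r+1)q)$-exact for all powers $q$ of $p$. Given the data (i)--(iii), at least one of the following holds.
\begin{enumerate}
\item The class $2K_Y+bL-\frac12H$ is $\QQ$-effective.
\item The line bundle $K_Y+bL+(r-b)H$ is effective. Moreover, either $T$ lies in a linear subspace of codimension $b$ in $\PP^{n+1}$, or $K_Y+bL+(r-b-1)H$ is effective.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $q\ge2m$ large enough for Proposition~\ref{prop:lower}, and set $M=(2r+1)q$. Build the monomial $G$ of that proposition one factor at a time:
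\[
1=G_0,\ G_1,\ \dots,\ G_{bq}=G,
\]
where each $G_\ell$ is the product of $G_{\ell-1}$ with one of the $f_i$.

Suppose that some $G_\ell$ has level greater than $(2r+\frac12)q$, and take the first one. By \eqref{eq:step} its level is at most $(2r+\frac12)q+m\le M$, so Proposition~\ref{prop:upper}(1) applies to it. As $\ell/q\le b$, and as $L$ and $H$ are effective, this gives (1).

Otherwise the level $j$ of $G$ is at most $(2r+\frac12)q$. It is a multiple of $q$, so $j\le M-q$. By Proposition~\ref{prop:upper}(2), the line bundle $K_Y+bL+(r-j/q)H$ is effective. By Proposition~\ref{prop:lower} we have $j/q\ge b$, and $j/q\ge b+1$ unless $T$ lies in a linear subspace of codimension $b$. This gives (2).
\end{proof}

\section{Exactness of general hypersurfaces}

We continue to work in characteristic $p>0$. Here we verify the hypothesis of Theorem~\ref{thm:dichotomy}.

\begin{theorem}\label{thm:exact}
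Let $r\ge1$, $n\ge9r+22$ and $d=n+2-r$. If $p\ge d^2$, then a very general hypersurface of degree $d$ in $\PP^{n+1}_k$ is $(q,(2r+1)q)$-exact for every power $q$ of $p$.
\end{theorem}

We restate exactness at a point as an open condition on the local equation, check this condition on one example, and then show that it fails only in codimension greater than $n$.

Fix $d$, $q$ and $M$. For a vector space $V$ with coordinates $x_1,\dots,x_N$, set
\[
\Pc(V)=\bigoplus_{j=1}^d\Sym^jV^*\qquad\text{and}\qquad A=k[x_1,\dots,x_N]/(x_1^q,\dots,x_N^q).
\]
Let $A_{\le j}$ be the sum of the graded pieces of $A$ of degree at most $j$. Every $f\in\Pc(V)$ satisfies $f^q=0$ in $A$. We call $f$ \textit{good} if the complex
\begin{equation}\label{eq:complex}
0\longrightarrow A_{\le j-d}\xrightarrow{\ f\ }A_{\le j}\xrightarrow{f^{q-1}}A
\end{equation}
is exact for all $j\le M$.

\begin{lemma}\label{lem:formal}\
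\begin{enumerate}
\item The good polynomials form a $\GL(V)$-invariant open subset of $\Pc(V)$.
\item If the restriction of $f$ to some subspace $U\subset V$ is good, then $f$ is good.
\item Let $X=(F=0)$ pass through $o=[1:0:\cdots:0]$. If $f=F(1,x_1,\dots,x_{n+1})$ is good, then conditions (a) and (b) of Definition~\ref{def:exact} hold at $o$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because exactness of \eqref{eq:complex} is an open condition, and because the ideal $(x_1^q,\dots,x_N^q)$ is $\GL(V)$-invariant.

For (2), split the coordinates as $(x',x'')$ with $U=(x''=0)$. Decomposing by monomials in $x''$, the complex \eqref{eq:complex} for $f(x',0)$ is a direct sum of complexes \eqref{eq:complex} for $f|_U$ with indices at most $j$. So $f(x',0)$ is good. By openness $f(x',tx'')$ is good for some $t\ne0$, and by invariance so is $f$.

For (3), setting $x_0=1$ identifies $(S/I^{[q]})_j$ with $A_{\le j}$, and we have $\Oc_o/\mf_o^{[q]}=A/fA$. Condition (a) is exactness on the left. An element of $A_{\le j}\cap fA$ is killed by $f^{q-1}$, so it lies in $fA_{\le j-d}$. This is condition (b).
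\end{proof}

Our example is built from Fermat polynomials. The next lemma is a version of the strong Lefschetz property for monomial complete intersections \cite{Stanley}, with the usual $\mathfrak{sl}_2$ proof. Related computations for diagonal forms and Frobenius powers go back to Han--Monsky \cite{HM} and Buchweitz--Chen \cite{BC}.

\begin{lemma}\label{lem:lefschetz}
Let $1\le\nu\le e<p$, let $A=k[y_1,\dots,y_\nu]/(y_1^q,\dots,y_\nu^q)$, and let $u=\sum y_i^e$. For $l\ge0$, multiplication by $u^l$ is injective on $A_\sigma$ whenever
\[
el+2\sigma\le\nu q(1-e/p).
\]
\end{lemma}

\begin{proof}
First consider $C=k[z_1,\dots,z_\nu]/(z_1^{c_1},\dots,z_\nu^{c_\nu})$, and assume that $t=\sum(c_i-1)$ is less than $p$. Let $E=\sum z_i$. We show by induction on $j$ that $E^l$ is injective on $C_j$ for $0\le l\le t-2j$.

Let $\partial=\sum\partial_i$, where $\partial_i$ acts on the $i$th tensor factor by $z_i^a\mapsto a(c_i-a)z_i^{a-1}$. The commutator $\partial E-E\partial$ acts on $C_j$ as $t-2j$. Suppose that $0\ne v\in C_j$ and $E^lv=0$, with $l\le t-2j$ minimal. Then $l\ge1$ and
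\[
0=\partial E^lv=E^l\partial v+l(t-2j-l+1)E^{l-1}v.
\]
Multiplying by $E$ gives $E^{l+1}\partial v=0$, so $\partial v=0$ by induction. The integers $l$ and $t-2j-l+1$ lie between $1$ and $p-1$. Hence $E^{l-1}v=0$, contradicting minimality.

Now set $q'=q/p$ and $z_i=y_i^{eq'}$, so that $u^{q'}=\sum z_i$. As a $k[z_1,\dots,z_\nu]$-module, $A$ is the direct sum of the modules $y^\gamma C$, where $0\le\gamma_i<eq'$ and $C$ is as above with $c_i=\lceil(q-\gamma_i)/eq'\rceil$. For each summand,
\[
t<\nu q/(eq')\le p\qquad\text{and}\qquad eq't\ge\nu(q-eq')-|\gamma|.
\]
The part of $y^\gamma C$ of degree $\sigma$ is either zero or $y^\gamma C_j$ with $\sigma=|\gamma|+eq'j$. In the second case
\[
eq'(t-2j)\ge\nu(q-eq')-2\sigma\ge el.
\]
So $l'=\lceil l/q'\rceil$ is at most $t-2j$ for every summand. Thus $u^{q'l'}$ is injective on $A_\sigma$, and so is $u^l$.
\end{proof}

\begin{proposition}\label{prop:example}
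Assume that $p\ge d^2$, that $1\le\nu\le d/2$, and that $M\le q\big(\nu-\frac{d+2}4\big)$. Set $d_1=\lfloor d/2\rfloor$, $d_2=\lceil d/2\rceil$,
\[
u=y_1^{d_1}+\dots+y_\nu^{d_1}\qquad\text{and}\qquad w=z_1^{d_2}+\dots+z_\nu^{d_2}.
\]
Then the polynomial $f=u+w+uw$ in $2\nu$ variables is good.
\end{proposition}

\begin{proof}
Set $\lambda=q(\nu-\frac14)$. We have $\nu d_i\le d_1d_2\le p/4$, so $\lambda\le\nu q(1-d_i/p)$ for $i=1,2$. The hypothesis on $M$ and the inequality $\lambda\le qd/2$ give
\begin{equation}\label{eq:numerics}
\lambda-M\ge q(d+1)/4,\qquad2M\le\lambda,\qquad M\le qd/4.
\end{equation}

Write $A=A'\otimes A''$ according to the two sets of variables. Decompose $A'$ into graded cyclic $k[u]$-modules and $A''$ into graded cyclic $k[w]$-modules. Then $A$ is a direct sum of graded blocks isomorphic to
\[
k[u,w]/(u^{a_1},w^{a_2}),\qquad1\le a_1,a_2\le q.
\]
The generator of a block is $\xi_1\otimes\xi_2$, where $\xi_i$ has some degree $\sigma_i$. Since $u^{a_1}\xi_1=0$ and $w^{a_2}\xi_2=0$, Lemma~\ref{lem:lefschetz} shows that
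\begin{equation}\label{eq:length}
d_ia_i>\lambda-2\sigma_i\qquad(i=1,2).
\end{equation}
The complex \eqref{eq:complex} is a direct sum over the blocks, so we may treat them one at a time. Fix $j\le M$ and set $\rho=j-\sigma_1-\sigma_2$. We may assume that $\rho\ge0$.

By \eqref{eq:numerics} and \eqref{eq:length} we have $d_ia_i>2(M-\sigma_i)\ge\rho$. So the part of the block of degree at most $j$ is the space $k[u,w]_{\le\rho}$ of polynomials of weighted degree at most $\rho$, with no relations. In particular, the first map in \eqref{eq:complex} is injective.

Modulo $f\cdot k[u,w]_{\le\rho-d}$, any element of $k[u,w]_{\le\rho}$ is a linear combination of
\[
1,\ u,\ \dots,\ u^{b_1},\ w,\ \dots,\ w^{b_2},\qquad\text{where }b_i=\lfloor\rho/d_i\rfloor.
\]
It remains to show that $f^{q-1}G\ne0$ in the block for every nonzero combination $G$ of these monomials. Since $(1+u)w\equiv-u$ modulo $f$, we have $(1+u)^{b_2}G\equiv P(u)$ modulo $f$, where
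\[
P(u)=(1+u)^{b_2}\,G\Big(u,\frac{-u}{1+u}\Big)
\]
is a polynomial of degree at most $b_1+b_2$. Comparing poles at $u=\infty$ and $u=-1$ shows that $P\ne0$. Let $l\le b_1+b_2$ be its order of vanishing at $u=0$. As $f^q=0$, the element $f^{q-1}G$ is a unit times $f^{q-1}u^l$.

For the standard grading in $u$ and $w$, the lowest degree part of $f^{q-1}u^l$ is
\[
(u+w)^{q-1}u^l=\sum_{i=0}^{q-1}(-1)^iu^{i+l}w^{q-1-i}.
\]
The term with $i=q-a_2$ is nonzero in the block as long as $l<a_1+a_2-q$. This inequality holds, because by \eqref{eq:length} and \eqref{eq:numerics}
\begin{align*}
a_1+a_2-b_1-b_2&>\frac{\lambda-2\sigma_1}{d_1}+\frac{\lambda-2\sigma_2}{d_2}-(M-\sigma_1-\sigma_2)\Big(\frac1{d_1}+\frac1{d_2}\Big)\\
&=\frac{(\lambda-M)d+(\sigma_2-\sigma_1)(d_2-d_1)}{d_1d_2}
\ \ge\ \frac{(\lambda-M)d-M}{d_1d_2}\ \ge\ \frac{qd^2/4}{d_1d_2}\ \ge\ q.\qedhere
\end{align*}
\end{proof}

To pass from one point of one hypersurface to all points of a general one, we let the linear subspace in Lemma~\ref{lem:formal}(2) vary. This is in the spirit of the Grassmannian technique of Riedl and Yang \cite{RY}. We need Green's hyperplane restriction theorem, which holds over any infinite field \cite[Thm.~4.2.12]{BH}. It has the following special case. If a space of forms of degree $j$ has codimension less than $\binom{c+j}j$ with $c\ge1$, then its restriction to a general hyperplane has codimension less than $\binom{c-1+j}j$. By iteration, it surjects onto the forms of degree $j$ on a general subspace of codimension $c$.

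\begin{proposition}\label{prop:codim}
Assume that there is a good polynomial in $\dim V-c$ variables. Then among the $f\in\Pc(V)$ with nonzero linear part, those that are not good have codimension at least $\binom{c+2}2$.
\end{proposition}

\begin{proof}
Suppose that $Z$ is an irreducible component of this locus of codimension less than $\binom{c+2}2$. As $\GL(V)$ is connected, it preserves $Z$. Let $W\subset\Pc(V)$ be the tangent space to $Z$ at a smooth point $f$. Filter $W$ by the order of vanishing at the origin, with graded pieces $\gr_jW\subset\Sym^jV^*$.

The space $W$ contains $\mathfrak{gl}(V)\cdot f$, and $f$ has nonzero linear part, so $\gr_1W=V^*$. For $j\ge2$, the codimension of $\gr_jW$ is less than $\binom{c+2}2\le\binom{c+j}j$. By Green's theorem, for a general $U\subset V$ of codimension $c$, every $\gr_jW$ surjects onto $\Sym^jU^*$. Hence $W$ surjects onto $\Pc(U)$, and the restriction map $Z\to\Pc(U)$ is dominant. The good polynomials form a nonempty open subset of $\Pc(U)$. So some member of $Z$ has a good restriction, which contradicts Lemma~\ref{lem:formal}(2).
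\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Fix $q$, and set
\[
M=(2r+1)q,\qquad\nu=2r+1+\left\lceil\tfrac{d+2}4\right\rceil,\qquad c=n+1-2\nu.
\]
We have $d\ge8r+24$, so $\nu\le2r+1+\frac{d+5}4\le d/2$. By Proposition~\ref{prop:example} there is a good polynomial in $n+1-c$ variables. Moreover
\[
c\ge\frac{n-7r-9}2>\frac n9+4,\qquad\text{so}\qquad\binom{c+2}2>\frac12\Big(\frac n9+5\Big)^2\ge\frac{10n}9>n.
\]

Work over $\overline{\mathbb F}_p$. Consider the constructible set of pairs $(F,o)$ such that $(F=0)$ is smooth at $o$ and one of the conditions (a), (b) fails there. By Lemma~\ref{lem:formal}(3) and Proposition~\ref{prop:codim}, its fiber over each $o\in\PP^{n+1}$ has codimension greater than $n$ among the forms vanishing at $o$. Its dimension is therefore less than $(n+1)+(\dim S_d-1)-n=\dim S_d$. So its image in $S_d$ lies in a proper closed subset defined over $\overline{\mathbb F}_p$. The equation of a very general hypersurface avoids this subset for every $q$.
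\end{proof}

\section{Birational automorphisms and fibrations}

We now apply Theorems~\ref{thm:dichotomy} and \ref{thm:exact}. Throughout, $X$ is a very general hypersurface of index $r\ge1$ and dimension $n\ge9r+22$.

In characteristic zero we use reduction modulo $p$ as follows. The coefficients of $X$ generate a polynomial ring $\ZZ[a]\subset k$. Any finite collection of varieties, maps and line bundles is defined over a finitely generated $\ZZ[a]$-algebra $\Lambda\subset k$, which we are free to localize at a nonzero element. The image of $\operatorname{Spec}\Lambda\to\operatorname{Spec}\ZZ[a]$ contains a dense open set, so it contains the prime ideal $(p)$ for all large $p$. Take $p\ge d^2$, and take a geometric point of $\operatorname{Spec}\Lambda$ lying over $(p)$. The fiber of $X$ at this point is a very general hypersurface in characteristic $p$. We call such a fiber a \textit{reduction} of the given data.

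\begin{proof}[Proof of Theorem A]
First assume that $k$ has characteristic $p\ge d^2$, and let $g\in\Bir(X)$. Let $Y\subset X$ be the open set on which $g^{-1}$ is defined, and let $\mu=g^{-1}\colon Y\to X$. The complement of $Y$ has codimension at least two. So $\operatorname{Pic}(Y)$ is generated by $L=\Oc_X(1)|_Y$, and a negative multiple of $L$ is not $\QQ$-effective. We have $K_Y=-rL$ and $H=m'L$, where $m'\ge1$ is the degree of the forms defining $g^{-1}$.

Apply Theorem~\ref{thm:dichotomy} with $b=r+1$, general linear forms $s_0,\dots,s_b$, and a general point $o$. Alternative (1) would give $1-r-m'/2\ge0$, which is false. So alternative (2) holds, and
\[
K_Y+(r+1)L-H=(1-m')L
\]
is effective. Hence $m'=1$ and $g$ is linear. By \cite[Thm.~5]{MM}, a very general hypersurface with $n\ge2$ and $d\ge3$ has no nontrivial linear automorphisms, in any characteristic. So $g$ is the identity.

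Now assume that $k$ has characteristic zero, and that $g\in\Bir(X)$ is not the identity. Spread out $g$, its inverse, and a point that is moved by $g$. After localizing $\Lambda$, every reduction of $g$ is a nontrivial birational automorphism. This contradicts the first case.
\end{proof}

Over the complex numbers, Theorem~\ref{thm:dichotomy} takes the following form.

\begin{proposition}\label{prop:complex}
Let $k=\mathbb C$, and consider data (i)--(iii) as in \S1 with $Y$ projective. If $2K_Y+bL$ is not big, then $K_Y+bL+(r-b)H$ is effective. If in addition $K_Y+bL+(r-b-1)H$ is not effective, then $T$ lies in a linear subspace of codimension $b$.
\end{proposition}

\begin{proof}
As $H$ is big, the class $2K_Y+bL-\frac12H$ is not pseudoeffective. By \cite[Thm.~0.2]{BDPP}, it has negative degree on a covering family of irreducible curves in $Y$. Spread out the data (i)--(iii), the variety $T$, and this family. After localizing $\Lambda$, we may assume that in every reduction:
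\begin{itemize}
\item the data still satisfy (i)--(iii), and $T$ is still the component of the fiber through $o$;
\item the curves are irreducible and cover $Y$;
\item the dimension of the linear span of $T$, and the values of $h^0$ for the two line bundles in the statement, are the same as over $\mathbb C$.
\end{itemize}
The curves rule out alternative (1) of Theorem~\ref{thm:dichotomy} for the reduction. So alternative (2) holds for the reduction, and hence over $\mathbb C$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Set $b=\dim B$. We may assume that $B$ is smooth and projective. Choose a smooth projective $Y$ with a birational morphism $\mu\colon Y\to X$ on which $\pi$ becomes a morphism. Let $Y_s$ be the fiber over a general point $s\in B$, and let $T_s=\mu(Y_s)$. Let $L$ be the pullback of a very ample line bundle on $B$, and let $s_0,\dots,s_b$ be the pullbacks of general sections. We take $o$ to be a general point of $T_s$.

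The restriction of $2K_Y+bL$ to $Y_s$ is $2K_{Y_s}$, which is not big. So $2K_Y+bL$ is not big. By Proposition~\ref{prop:complex},
\[
K_{Y_s}+(r-b)H|_{Y_s}\quad\text{is effective.}
\]
As $H|_{Y_s}$ is big, this shows that $b\le r$, and that $K_{Y_s}$ is effective if $b=r$. This proves (1).

In the situation of (2), the class $K_{Y_s}+(r-b-1)H|_{Y_s}$ is not effective. Indeed, for $b=r$ it equals $K_{Y_s}-H|_{Y_s}$, and for $b=r-1$ it equals $K_{Y_s}$. By Proposition~\ref{prop:complex}, $T_s$ lies in a linear subspace $P_s\subset\PP^{n+1}$ of codimension $b$. We have $2b<n$. So by the Lefschetz hyperplane theorem, every subvariety of $X$ of codimension at most $b$ has degree divisible by $d$. It follows that $X$ contains no linear space of the dimension of $P_s$, and that $X\cap P_s=T_s$ as cycles.

After blowing up $B$, the spaces $P_s$ extend to a projective bundle $P\to B$, with a morphism $\rho\colon P\to\PP^{n+1}$ that embeds each fiber linearly. The divisor $\rho^*X$ contains no fiber of $P\to B$, and it meets the general fiber in $T_s$ with multiplicity one. So it is reduced and irreducible, and $\rho$ maps it birationally onto $X$. Therefore
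\[
d\cdot\rho^*\Oc(1)^{n+1}=\rho^*X\cdot\rho^*\Oc(1)^n=d.
\]
Thus $\rho$ is birational. The composition of $\rho^{-1}$ with $P\to B$ is the required extension of $\pi$.
\end{proof}

\begin{proof}[Proof of Corollary C]
Resolve the given map by birational morphisms $\mu\colon Y\to X$ and $\mu'\colon Y\to X'$, with $Y$ smooth and projective. Set $L=\mu'^*L'$ and $b=r+1$, and take general sections $s_i$ and a general point $o$. Write $\mu'_*H\equiv m'L'$ with $m'>0$.

The class $\mu'_*(2K_Y+bL)\equiv(r+1-2r')L'$ is not big, so $2K_Y+bL$ is not big. By Proposition~\ref{prop:complex}, $K_Y+(r+1)L-H$ is effective. Pushing forward gives $m'\le r+1-r'\le1$.

The Jacobian divisor $\Delta\sim K_Y+rH$ of $\mu$ is effective, and $\mu'_*\Delta\equiv(rm'-r')L'$ with $rm'-r'\le0$. Hence $\mu'_*\Delta=0$, so every $\mu$-exceptional divisor is $\mu'$-exceptional. Both $X$ and $X'$ are $\QQ$-factorial of Picard number one, so $\mu$ and $\mu'$ contract the same number of divisors. Thus $X\dra X'$ is an isomorphism in codimension one. It sends $\Oc_X(1)$ to an ample class, so it is an isomorphism.
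\end{proof}

\begin{remark}
The hypothesis $r'\ge r$ in Corollary C cannot be weakened to $r'\ge r-1$. Let $r\ge2$, and let $Q(x_0,\dots,x_{n+1})$ be a general quadric. The complete intersection
\[
X'=(F=x_0x_{n+2}-Q=0)\subset\PP^{n+2}
\]
is birational to $X$ by projection. Its class group is generated by $\Oc(1)$, and it has index $r-1$.
\end{remark}

\end{document}
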